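\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dist}{dist}

\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}

\title{Growth of Sobolev norms for the Schr\"odinger equation in balls and boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Bourgain proved that on a torus the Sobolev norms of solutions of the
Schr\"odinger equation with a smooth bounded time-dependent potential are
$O(t^\e)$ for every $\e>0$. We study the same question for the Dirichlet
problem. We prove that the bound holds in the ball in every dimension. It
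fails in the three-dimensional cube, where an analytic potential tending to
zero can make the energy grow like a power of $t$. In a general rectangular
box it holds if and only if the spectrum has gaps of polynomial size.
\end{abstract}

\section*{Introduction}

Let $\Omega$ be the unit ball or a box $(0,a_1)\times\cdots\times(0,a_d)$ in
$\R^d$, and let $H=-\Delta$ be the Dirichlet Laplacian, with domain
$\cD=H^2(\Omega)\cap H^1_0(\Omega)$. We consider the equation
\begin{equation}\label{schr}
i\pa_t u=Hu+V(t,x)u .
\end{equation}
The potential $V$ is {\em admissible} if it is real and smooth, and it and
each of its derivatives are bounded on $\R\times\bar\Omega$. It is {\em
analytic} if, in addition, its derivatives of order $n$ are bounded by
$C^{n+1}n!$. The $L^2$ norm $\|u\|$ of a solution is conserved. Since the
derivative of $\langle (H+V)u,u\rangle$ is $\langle (\pa_tV)u,u\rangle$, the
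{\em energy} $\|\nabla u(t)\|^2$ grows at most linearly.

By a theorem of Bourgain \cite{B}, much more is true when $\Omega$ is replaced
by the standard torus: every Sobolev norm of a smooth solution is $O(|t|^\e)$
for all $\e>0$. This was extended by Delort \cite{D1} to Zoll manifolds and
certain surfaces of revolution, by Berti and Maspero \cite{BM} to all flat
tori, and by Bambusi and Langella \cite{BL} to a large class of quantum
integrable systems. For analytic and Gevrey potentials on the torus the bound
is a power of $\log|t|$ (\cite{W,FZ}; see \cite{WX} for larger classes). An
older method, due to Nenciu \cite{N} and developed in \cite{MR}, gives
$O(|t|^\e)$ for operators with increasing spectral gaps, such as the
Laplacian on an interval. Growth like a power of $t$ is known for
perturbations of operators with equally spaced eigenvalues \cite{D2,T}, and
for potentials that are rough in time \cite{EKS}.

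As far as we know, it has remained open whether Bourgain's theorem holds in
bounded domains of dimension $d\ge2$, even in the disk and the cube. The
abstract theorem of \cite{BL} does not apply, since multiplication by a smooth
function need not preserve the domain of the operator $H^2$. A box can be
unfolded to a torus, but the reflected potential is in general only Lipschitz.
We will show that the answer is yes for the ball and no for the cube.

We say that a solution has {\em order} $k\ge1$ if it belongs to
$C^k(\R;L^2)\cap C^{k-1}(\R;\cD)$, and that it is {\em regular} if it has
every order. Initial values in $\cD$ give solutions of order $1$. In the ball,
the regular solutions are those that are smooth on $\R\times\bar\Omega$. We
call $\Omega$ {\em stable} if, for every admissible $V$ and every regular
solution,
\[
\|\pa_t^ku(t)\|_{H^2}=O(|t|^\e),\quad |t|\to\infty,
\qquad\mbox{for all } k\ge0,\ \e>0 .
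\]
Our first result concerns the ball. No symmetry of $V$ or $u$ is assumed.

\begin{theo}\label{ball}
The unit ball of $\R^d$, $d\ge2$, is stable. More precisely, let $V$ be
admissible and let $k\ge1$.

\noindent
a) For every $\e>0$ there is $C$ such that, for all solutions of order $k$ and
all $t,t'\in\R$,
\[
\|u(t)\|_{H^{2k}}\le C\|u(t')\|_{H^{2k}}+C(2+|t-t'|)^\e\|u\| .
\]

\noindent
b) If $V$ is analytic, then $(2+|t-t'|)^\e$ can be replaced by
$(\log(2+|t-t'|))^{125k}$.
\end{theo}

Interpolating the case $k=1$ with the conservation of the $L^2$ norm, we see
that the energy is $O(|t|^\e)$ for all initial values in $H^1_0$.

The eigenvalues of a box are
\[
\lambda(p)=\pi^2\sum_{i=1}^d p_i^2/a_i^2,\qquad p\in\N^d,\quad \N=\{1,2,\dots\}.
\]
Let $G(X)$ be the length of the longest open subinterval of $[0,X]$ that
contains none of them. Let $\cV_0$ be the space of admissible potentials that
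tend to $0$ with all their derivatives, uniformly in $x$, as $|t|\to\infty$.
The suprema of the derivatives make it a Fr\'echet space.

\begin{theo}\label{box}
Let $\Omega$ be a box in $\R^d$, and let $\sigma=1/(4d+8)$.

\noindent
a) $\Omega$ is stable if and only if there is $\delta>0$ such that
$G(X)\ge X^\delta$ for all large $X$.

\noindent
b) If $\Omega$ is not stable, there are $V\in\cV_0$ and a regular solution with
\begin{equation}\label{growth}
\limsup_{t\to+\infty}\ t^{-\sigma}\|\nabla u(t)\|^2=\infty .
\end{equation}
Moreover, for each nonzero $u(0)\in H^1_0$, \eqref{growth} holds for all $V$
in a dense $G_\delta$ subset of $\cV_0$.

\noindent
c) If $d\ge4$, then $\Omega$ is not stable, and there are $V\in\cV_0$ and a
regular solution with $t^{-\sigma}\|\nabla u(t)\|^2\to\infty$ as $t\to+\infty$.

\noindent
d) If $\Omega$ is a cube and $d\ge3$, there are an analytic $V\in\cV_0$,
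polynomial in $x$, and a regular solution with
$t^{-1/20}\|\nabla u(t)\|^2\to\infty$ as $t\to+\infty$.
\end{theo}

We do not expect the exponents in these theorems to be optimal. For the square,
part (a) turns stability into a question about the gaps between sums of two
squares, which we do not decide. It is known that
$c\log X\le G(X)\le CX^{1/4}$ in that case \cite{R,BC}. The expected bound
$G(X)=O(X^\e)$ would imply that the square is not stable.

Both theorems reflect the same effect of the boundary. The matrix elements of
a smooth function decay only like a power in a quantum number that counts
oscillations transversal to a wall. The ball has one such quantum number, and
it is determined by the eigenvalue and the angular momentum. We can therefore
avoid it by working with the frequency in time and the angular momentum alone.
In a box every quantum number is of this kind. A single polynomial then couples
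any two eigenfunctions with a strength that is only polynomially small, and
nothing but a spectral gap can hold the solution back.

In Section \ref{sec:barriers} we prove an almost conservation law for the mass
enclosed by a barrier in frequency space. In Section \ref{sec:bessel} we build
such barriers between the zeros of the Bessel functions, and in Section
\ref{sec:upper} we deduce the upper bounds. Section \ref{sec:transitions} shows
how to carry one eigenfunction of a box to another in polynomial time. These
transitions are chained together in Section \ref{sec:lower} to finish the proof
of Theorem \ref{box}. Section \ref{sec:walls} applies Theorem \ref{ball} to a
moving ball. Appendix A collects the facts on regularity that we use, and
Appendix B bounds $G(X)$ for $d\ge4$ by Poisson summation.

\section{Barriers}
\label{sec:barriers}

As in \cite{B}, we regard a solution as a function on space-time. If $\Omega$
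is the ball, let $\cH_\ell\subset L^2(\Omega)$ be the space of functions that
restrict to a spherical harmonic of degree $\ell$ on almost every sphere
$|x|=r$, and let $Y=\R\times\{0,1,2,\dots\}$. If $\Omega$ is a box, let
$\cH_0=L^2(\Omega)$ and $Y=\R\times\{0\}$. We give $Y$ the distance
$\max(|\tau-\tau'|,|\ell-\ell'|)$ and define the joint spectrum by
\[
\Sigma=\{(\lambda,\ell)\in Y:\ \lambda\mbox{ is an eigenvalue of $H$ on }\cH_\ell\}.
\]
The Fourier transform $\hat f(\tau)=\int e^{it\tau}f(t)\,dt$ turns $i\pa_t$
into multiplication by $\tau$. For a Borel set $Z\subset Y$, let $P_Z$ be the
orthogonal projection of $L^2(\R\times\Omega)$ that keeps the $\cH_\ell$
component of $\hat f(\tau)$ when $(\tau,\ell)\in Z$ and discards it otherwise.
It commutes with the self-adjoint operator $L=i\pa_t-H$.

Fix a real even function $\chi\in C_0^\infty(-1,1)$ that equals $1$ on
$[-1/2,1/2]$ and satisfies $|\chi^{(n)}|\le C^{n+1}(n!)^2$. Define $\vartheta$
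by $\hat\vartheta=\chi$, and put $\vartheta_B(t)=B\vartheta(Bt)$.

\begin{prop}\label{band}
Let $V$ be admissible. For $B\ge1$ there is a real function $V_B$ such that
\[
P_ZV_BP_{Z'}=0\quad\mbox{whenever }\dist(Z,Z')\ge B,
\]
and such that $\eta(B)=\sup|V-V_B|$ is $O(B^{-M})$ for every $M$. If $V$ is
analytic, then $\eta(B)\le Ce^{-c\sqrt B}$.
\end{prop}

\begin{proof}
Convolve $V$ in $t$ with $\vartheta_B$. The function $\vartheta$ has integral
$1$ and its higher moments vanish, so by Taylor's formula the error is at most
\[
\frac{\sup|\pa_t^MV|}{M!\,B^M}\int|t|^M|\vartheta(t)|\,dt .
\]
For analytic $V$ this is at most $C^{M+1}(M!)^2B^{-M}$, and we take $M$ near a
small multiple of $\sqrt B$. In a box, let $V_B=\vartheta_B*V$.

In the ball, we also delete the spherical harmonics of degree $\ge B$ from
$\vartheta_B*V$ on each sphere $|x|=r$. The functions
$\omega\mapsto(\vartheta_B*V)(t,r\omega)$ are smooth, or analytic, on the unit
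sphere, uniformly in $t$, $r$ and $B$. The additional error is thus
$O(B^{-M})$, or $O(e^{-cB})$. In both domains, multiplication by $V_B$ changes
$\tau$ and $\ell$ by less than $B$.
\end{proof}

For $Z\subset Y$, let $\pa_rZ$ be the set of points at distance at most $r$
from both $Z$ and its complement $Z^c$.

\begin{defi}
A Borel set $Z\subset Y$ is a {\rm barrier of width $D$} if
$\Sigma\cap\pa_DZ=\emptyset$.
\end{defi}

For a solution $u$ and $s\in\R$, put $f_s(t,x)=\chi(t-s)u(t,x)$. The mass at
frequencies above $\Lambda$ near time $s$ is
\[
\cM(s,\Lambda)=\|P_{\{|\tau|>\Lambda\}}f_s\|^2\le C\|u\|^2 .
\]

\begin{prop}\label{flux}
Suppose that there is a barrier $Z$ of width $D\ge1$ with
$\{|\tau|\le\Lambda\}\subset Z\subset\{|\tau|\le\Lambda'\}$. Then every
solution of order $1$ satisfies
\[
\cM(t,\Lambda')\le\cM(t',\Lambda)+C_MD^{-M}|t-t'|\,\|u\|^2
\]
for all $M$. If $V$ is analytic, $C_MD^{-M}$ can be replaced by
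$C\exp(-D^{1/5})$. The constants do not depend on $Z$, $D$, $\Lambda$ or
$\Lambda'$.
\end{prop}

\begin{proof}
Let $\|u\|=1$ and $F(s)=\|P_{Z^c}f_s\|^2$. Since
$\cM(s,\Lambda')\le F(s)\le\cM(s,\Lambda)$, it suffices to bound $F'(s)$. Put
$g_n=\chi^{(n)}(t-s)u$, so that $g_0=f_s$. These functions lie in the domain of
$L$, and
\begin{equation}\label{local}
Lg_n=Vg_n+ig_{n+1}.
\end{equation}
Because $\langle Lg_0,P_{Z^c}g_0\rangle$ and
$\langle VP_{Z^c}g_0,P_{Z^c}g_0\rangle$ are real,
\[
|F'(s)|=2|\mathrm{Re}\,\langle g_1,P_{Z^c}g_0\rangle|
=2|\mathrm{Im}\,\langle VP_Zg_0,P_{Z^c}g_0\rangle| .
\]
This is bounded, so we may assume that $D$ is large. Let $B=\sqrt D$ and
$K_j=\pa_{jB}Z$. The set $Z\setminus K_1$ is at distance at least $B$ from
$Z^c$, so Proposition \ref{band} gives
\begin{equation}\label{fluxbound}
|F'(s)|\le C\|P_{K_1}g_0\|+C\eta(B).
\end{equation}

Let $M$ be an integer with $1\le M\le\sqrt D/2$, and let $1\le j\le M$. By the
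triangle inequality, $\dist(K_j,K_{j+1}^c)\ge B$ and
$\dist(K_j,\Sigma)\ge D-jB\ge D/2$. The second inequality shows that $L$ has an
inverse of norm at most $2/D$ on the range of $P_{K_j}$. By \eqref{local} and
Proposition \ref{band},
\[
\|P_{K_j}g_n\|\le\frac CD\Big(\|P_{K_{j+1}}g_n\|+\|P_{K_{j+1}}g_{n+1}\|\Big)
+\eta(B)\|g_n\| .
\]
Put $b_j=\max_{n<j}\|P_{K_j}g_n\|$ and
$\Gamma=\max_{n\le M}\|\chi^{(n)}\|_{L^2}\le C(CM^2)^M$. Then
$b_j\le(C/D)b_{j+1}+\eta(B)\Gamma$ and $b_{M+1}\le\Gamma$. Hence
\[
b_1\le C(CM^2/D)^M+C(CM^2)^M\eta(\sqrt D).
\]
For fixed $M$ this is $O(D^{-M})$. If $V$ is analytic, then
$\eta(\sqrt D)\le C\exp(-cD^{1/4})$, and $M=\lfloor D^{1/5}\rfloor$ gives
$b_1\le C\exp(-D^{1/5})$. The proposition now follows from \eqref{fluxbound}.
\end{proof}

\section{Clusters of Bessel zeros}
\label{sec:bessel}

In the ball, $\Sigma$ consists of the points
\[
(j_{\nu,m}^2,\ell),\qquad \nu=\ell+d/2-1,\quad \ell\ge0,\quad m\ge1,
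\]
where $j_{\nu,m}>\nu$ is the $m$th positive zero of $J_\nu$. As in work on the
Weyl formula for the disk (see \cite{CdV}), we treat $(\nu,m)$ as a lattice
point near a convex curve. For $\nu\ge0$ and $k>0$, define
\[
\beta=\arccos\min(\nu/k,1),\qquad
\Phi(\nu,k)=\frac k\pi(\sin\beta-\beta\cos\beta).
\]
The function $\Phi$ is $C^1$, and
\begin{equation}\label{derivs}
\pa_k\Phi=\frac{\sin\beta}\pi,\qquad \pa_\nu\Phi=-\frac\beta\pi,\qquad
\pa_\nu^2\Phi=\frac1{\pi k\sin\beta}\ \ \mbox{if }\beta>0 .
\end{equation}
Filonov, Levitin, Polterovich and Sher \cite[Theorem 1.4]{FLPS} bound the phase
of the Bessel functions from both sides. At $k=j_{\nu,m}$ their bounds say
that, for all $\nu\ge0$ and $m\ge1$,
\[
0<\Phi(\nu,k)+\frac14-m<\frac{3k^2+2\nu^2}{24\pi(k^2-\nu^2)^{3/2}} .
\]
In particular $\Phi>3/4$. Since $\beta\cos\beta\ge\sin\beta\cos^2\beta$, we
have $k\sin^3\beta\ge\pi\Phi>2$. Therefore
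\begin{equation}\label{zeros}
0<\Phi(\nu,k)+\frac14-m<\frac1{15k\sin^3\beta}<\frac1{30},\qquad k=j_{\nu,m}.
\end{equation}
We also need the inequality
\begin{equation}\label{minmax}
|j_{\nu,m}^2-j_{\nu',m}^2|\ge|\nu^2-\nu'^2|,\qquad \nu,\nu'\ge1 .
\end{equation}
It follows from the min-max principle, because $j_{\nu,m}^2$ is the $m$th
Dirichlet eigenvalue of $-\pa_r^2+(\nu^2-1/4)r^{-2}$ on $(0,1)$ and
$r^{-2}\ge1$ there.

Let $\Lambda$ be large and put $D=\Lambda^{1/25}$. A {\em chain} of length $n$
is a sequence $z_0,\dots,z_n$ of distinct points of $\Sigma$ in which
consecutive points are at distance at most $D$. The next proposition takes the
place of Bourgain's cluster lemma for the torus.

\begin{prop}\label{chains}
If $\Lambda$ is large, there is no chain of length $n=\lfloor D^2\rfloor$ in
the region $\Lambda\le\tau\le4\Lambda$.
\end{prop}

\begin{proof}
Suppose that there is one, and write $\nu_i$, $m_i$ and $k_i=j_{\nu_i,m_i}$ for
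the parameters of $z_i$. Let $N=\sqrt\Lambda=D^{25/2}$. Then
\[
N\le k_i\le2N,\qquad |k_i-k_0|\le D^3/N,
\]
and the convex hull $I$ of the $\nu_i$ has length at most $D^3$. Let $\beta_0$
be the value of $\beta$ at $(\nu_0,k_0)$. The function $\arccos$ is H\"older
continuous of order $1/2$, so
\begin{equation}\label{angle}
\beta=\beta_0+O\big((D^3/N)^{1/2}\big)=\beta_0+o(1/D)
\quad\mbox{for }\nu\in I,\ |k-k_0|\le D^3/N .
\end{equation}
Put $g(\nu)=\Phi(\nu,k_0)$. By \eqref{derivs},
$|\Phi(\nu_i,k_i)-g(\nu_i)|\le D^3/N$. Hence \eqref{zeros} gives
\begin{equation}\label{rough}
|(m_i-m_j)-(g(\nu_i)-g(\nu_j))|<1/2 .
\end{equation}
If $\nu_i=\nu_j$, it follows that $m_i=m_j$ and $z_i=z_j$. So the $\nu_i$ are
distinct.

Case 1. $\beta_0<1/D$. This is the sector of the whispering gallery modes. By
\eqref{derivs} and \eqref{angle}, $|g'|\le3/(2\pi D)$ on $I$. Thus
$|g(\nu_1)-g(\nu_0)|<1/2$, and \eqref{rough} forces $m_1=m_0$. But
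$\nu_0=k_0\cos\beta_0\ge N/2$ and $|\nu_1-\nu_0|\ge1$, so \eqref{minmax} gives
$|k_1^2-k_0^2|\ge N/2>D$. This is a contradiction.

Case 2. $\beta_0\ge1/D$. Now $\beta\ge1/(2D)$ in \eqref{angle}, and
\eqref{zeros} and \eqref{derivs} give
\[
m_i=g(\nu_i)+\frac14+O(D^3/N),\qquad
\frac1{2\pi N}\le g''\le\frac{CD}N\quad\mbox{on }I .
\]
We use Jarn\'\i k's argument \cite{J1} for lattice points on a convex curve.
Let $\nu_a<\nu_b<\nu_c$ be the smallest, a middle one and the largest of the
$\nu_i$. The integers $p=\nu_b-\nu_a$ and $q=\nu_c-\nu_b$ are at least
$(n-1)/2$, and $p+q\le D^3$. For some $\nu_*\in I$,
\[
qm_a-(p+q)m_b+pm_c=(p+q)\Big(\frac{pq}2\,g''(\nu_*)+O(D^3/N)\Big).
\]
The right side is positive, because $pq\,g''(\nu_*)\ge cD^4/N$. It is at most
$CD^{10}/N=CD^{-5/2}<1$. The left side is an integer, which is again a
contradiction.
\end{proof}

\begin{prop}\label{ballbarrier}
For every large $\Lambda$ the ball has a barrier $Z$ of width
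$\Lambda^{1/25}/3$ with
$\{|\tau|\le\Lambda\}\subset Z\subset\{|\tau|\le4\Lambda\}$.
\end{prop}

\begin{proof}
Let $\Sigma_0$ consist of the points of $\Sigma\cap\{\tau\le2\Lambda\}$ and all
points joined to them by chains. Suppose that a point of $\Sigma_0$ had
$\tau>3\Lambda$. A shortest chain from $\{\tau\le2\Lambda\}$ to this point
would have length at least $\Lambda/D$. Its first $\lfloor D^2\rfloor$ steps
would lie in $2\Lambda-D\le\tau\le2\Lambda+D^3$, contrary to Proposition
\ref{chains}. Hence $\Sigma_0\subset\{0<\tau\le3\Lambda\}$. Let
\[
Z=\{|\tau|\le\Lambda\}\cup\{y\in Y:\ \dist(y,\Sigma_0)\le D/2\}.
\]
Points of $\Sigma_0$ are at distance at least $D/2$ from $Z^c$. The other
points of $\Sigma$ have $\tau>2\Lambda$ and are at distance more than $D$ from
$\Sigma_0$, so they are at distance at least $D/2$ from $Z$. Thus
$\Sigma\cap\pa_{D/3}Z=\emptyset$.
\end{proof}

\section{Upper bounds}
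\label{sec:upper}

Let $u$ be a solution of order $k$ with $\|u\|=1$, and put
\[
\cN_k(t)=\sum_{j=0}^k\|\pa_t^ju(t)\| .
\]
By Proposition \ref{regularity} (a) in Appendix A, $\cN_k(s)$ is comparable to
the norm of $f_s$ in $H^k(\R;L^2)$. Plancherel's theorem then gives, uniformly
in $s$ and $u$,
\begin{equation}\label{dyadic}
\cN_k(s)^2\asymp1+\sum_{\Lambda}\Lambda^{2k}\cM(s,\Lambda),
\end{equation}
where $\Lambda$ runs over $1,4,4^2,\dots$

\begin{proof}[Proof of Theorem \ref{ball}]
Let $T=2+|t-t'|$. By Propositions \ref{flux} and \ref{ballbarrier},
\[
\cM(t,4\Lambda)\le\cM(t',\Lambda)+Tr(\Lambda)
\]
for large $\Lambda$, where $r(\Lambda)=O(\Lambda^{-M})$ for every $M$. If $V$
is analytic, then $r(\Lambda)\le C\exp(-c\Lambda^{1/125})$. We use this
estimate in \eqref{dyadic} for $\Lambda\ge\Lambda_0$, and the bound $\cM\le C$
for the remaining terms. The result is
\[
\cN_k(t)^2\le C\Lambda_0^{2k}+C\cN_k(t')^2
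+CT\sum_{\Lambda\ge\Lambda_0}\Lambda^{2k}r(\Lambda).
\]
The last term is bounded if we take $\Lambda_0=C_0T^{\e/k}$ with $C_0$ large.
In the analytic case it is bounded if $\Lambda_0=C_0(\log T)^{125}$. By
Proposition \ref{regularity} (b), $\cN_k(t)$ is comparable to
$\|u(t)\|_{H^{2k}}$ and dominates $\|\pa_t^{k-1}u(t)\|_{H^2}$. This gives (a),
(b) and the stability of the ball.
\end{proof}

The same argument gives one direction of Theorem \ref{box} (a). It is a version
of the results on increasing gaps in \cite{N,MR}.

\begin{prop}\label{gapstable}
A box for which $G(X)\ge X^\delta$ for some $\delta>0$ and all large $X$ is
stable.
\end{prop}

\begin{proof}
Let $\tau_0$ be the midpoint of a longest gap in $[0,X]$. Then
$X^\delta/2\le\tau_0\le X$, and $\{|\tau|\le\tau_0\}$ is a barrier of width
$X^\delta/3$. If $u$ is regular, $\cM(0,\Lambda)$ decreases faster than any
power of $\Lambda$. Hence, by Proposition \ref{flux},
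$\cM(t,X)\le C_M(1+|t|)X^{-M}$ for every $M$. Since $\cM$ is also bounded,
\[
\cM(t,X)\le C_{M,\e}(1+|t|)^\e X^{-\e M},\qquad 0<\e<1 .
\]
Take $M>2k/\e$. Then \eqref{dyadic} gives $\cN_k(t)^2=O(|t|^\e)$, and we
conclude by Proposition \ref{regularity} (b).
\end{proof}

\section{Resonant transitions}
\label{sec:transitions}

We will move the solution between two eigenfunctions by forcing it at the
difference of their eigenvalues, after a small static potential has removed the
competing resonances. Both devices are familiar in quantum control
\cite{C,CMSB}. What we need in addition is that all the losses be polynomial in
the energy. We begin with a quantitative form of the rotating wave
approximation (compare \cite{C}).

\begin{prop}\label{rabi}
Let $A$ be a self-adjoint operator with an orthonormal basis of eigenvectors.
Let $\varphi$ and $\varphi'$ be two of them, with eigenvalues $E$ and
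$E+\omega$, where $\omega\ge\gamma>0$. Suppose that the eigenvalues of all the
other basis vectors are at distance at least $\gamma$ from $E+j\omega$ for
$j=-1,0,1,2$. Let $W$ be self-adjoint, with $\|W\|\le1$ and
$\kappa=\langle W\varphi,\varphi'\rangle$ real and nonzero. For $\alpha>0$, let
\[
i\pa_tu=(A+2\alpha\cos(\omega t)W)u,\qquad u(0)=\varphi .
\]
Then, for $0\le t\le T=\pi/(2\alpha|\kappa|)$, $u(t)$ is within
$27\alpha/(\gamma|\kappa|)$ of
\[
v(t)=\cos(\alpha\kappa t)e^{-iEt}\varphi-i\sin(\alpha\kappa t)e^{-i(E+\omega)t}\varphi' .
\]
\end{prop}

\begin{proof}
Put $c_{-1}=c_1=\cos(\alpha\kappa t)$, $c_0=c_2=-i\sin(\alpha\kappa t)$, and
\[
g_{-1}=W\varphi,\quad g_0=W\varphi'-\kappa\varphi,\quad
g_1=W\varphi-\kappa\varphi',\quad g_2=W\varphi' .
\]
With $P=i\pa_t-A-2\alpha\cos(\omega t)W$, a direct calculation gives
\[
Pv=-\alpha\sum_{j=-1}^2c_je^{-i(E+j\omega)t}g_j .
\]
We have $\|g_j\|\le1$, $g_0\perp\varphi$ and $g_1\perp\varphi'$. By the
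hypothesis on the spectrum there are $h_j$ with $(E+j\omega-A)h_j=g_j$ and
$\|h_j\|\le1/\gamma$. Let $w=\alpha\sum_jc_je^{-i(E+j\omega)t}h_j$. Then
$\|w\|\le4\alpha/\gamma$, and
\[
P(v+w)=i\alpha\sum_j\dot c_je^{-i(E+j\omega)t}h_j-2\alpha\cos(\omega t)Ww
\]
has norm at most $12\alpha^2/\gamma$. By Duhamel's formula,
$\|u-v\|\le8\alpha/\gamma+12\alpha^2T/\gamma$. This gives the stated bound,
since $|\kappa|\le1$.
\end{proof}

Now let $\Omega$ be a box; constants may depend on it. Its normalized
eigenfunctions are
\[
e_p(x)=\prod_{i=1}^da_i^{-1/2}s_{p_i}(x_i/a_i),\qquad s_n(y)=\sqrt2\sin(\pi ny).
\]
We couple them by $W(x)=\prod_i(x_i/a_i)^2$. The matrix elements of $W$ are
products of the numbers
\begin{equation}\label{coupling}
\int_0^1y^2s_ns_{n'}\,dy=
\begin{cases}
\dfrac{8(-1)^{n+n'}nn'}{\pi^2(n^2-n'^2)^2},& n\ne n',\\[3mm]
\dfrac13-\dfrac1{2\pi^2n^2},& n=n',
\end{cases}
\end{equation}
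which have absolute value at least $c\max(n,n')^{-3}$.

For the static potential we use the functions
\[
q_r(y)=-2\sum_{n\ge1}n^{-2r}\cos(2\pi ny),\qquad r=1,2 .
\]
On $[0,1]$ they are multiples of the Bernoulli polynomials of degrees $2$ and
$4$, and $\int_0^1q_rs_n^2\,dy=n^{-2r}$. For $b\in[-1,1]^{2d}$, put
\[
Q_b(x)=\sum_{i,r}b_{i,r}\,q_r(x_i/a_i),\qquad
\xi(p)=(p_i^{-2r})_{i,r}\in\R^{2d}.
\]
The operator $H+\mu Q_b$ is a sum of $d$ operators in one variable. When
$\mu=0$, the eigenvalues of each of these are simple and uniformly separated.
Perturbation theory therefore shows that, for small $\mu>0$, $H+\mu Q_b$ has an
orthonormal basis of real product eigenfunctions $\varphi_p$. Each factor of
$\varphi_p$ is within $C\mu$ in $L^2$ of the corresponding factor of $e_p$, and
the eigenvalues are
\begin{equation}\label{perturb}
E(p)=\lambda(p)+\mu\,b\cdot\xi(p)+O(\mu^2).
\end{equation}
These estimates are uniform in $p$ and $b$.

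\begin{prop}\label{separate}
There are $c_1,c_2>0$ with the following property. Let $N$ be large,
$\mu=c_1N^{-d-5}$ and $\gamma=c_2N^{-2d-10}$. If
$\lambda(p)+1\le\lambda(p')\le N^2$, then there is $b\in[-1,1]^{2d}$ such that
\[
|E(z)-(1-j)E(p)-jE(p')|\ge\gamma
\]
for all $z\in\N^d\setminus\{p,p'\}$ and $j=-1,0,1,2$.
\end{prop}

\begin{proof}
By \eqref{perturb}, the quantity to be bounded below is
$|\theta+\mu\,b\cdot v+O(\mu^2)|$, where
\[
\theta=\lambda(z)-(1-j)\lambda(p)-j\lambda(p'),\qquad
v=\xi(z)-(1-j)\xi(p)-j\xi(p').
\]
If $|\theta|\ge1$, it is at least $1/2$. If $|\theta|<1$, then $|z|\le CN$, and
there are boundedly many choices of $z_d$ once $j$ and $z_1,\dots,z_{d-1}$ are
given. So we have to deal with at most $CN^{d-1}$ pairs $(z,j)$.

We claim that $|v|_\infty\ge cN^{-6}$ for each of them. If $n\ne n'$ are at
most $CN$, then $|n^{-2}-n'^{-2}|\ge cN^{-3}$. This proves the claim for $j=0$
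and $j=1$. For $j=-1$, choose $i$ with $p_i\ne p_i'$ and write
\[
p_i^{-2}=y,\qquad p_i'^{\,-2}=y+h,\qquad z_i^{-2}=y-h+w .
\]
The two components of $v$ with index $i$ are $w$ and $2h^2+w(2y-2h+w)$. Since
$|2y-2h+w|\le3$, we get $4|v|_\infty\ge2h^2\ge cN^{-6}$. The case $j=2$ is the
same, with $p$ and $p'$ exchanged.

Let $\rho=c_0N^{-d-5}$, and choose $b$ at random, uniformly in $[-1,1]^{2d}$.
For each pair, the probability that $|\theta+\mu\,b\cdot v|<\mu\rho$ is at most
$\rho/|v|_\infty$. The sum of these probabilities is at most $Cc_0$, whatever
the value of $\mu$. We fix $c_0$ so that $Cc_0<1$, and then $c_1$ so small that
the term $O(\mu^2)$ is at most $\mu\rho/2$. Some $b$ then has the required
property with $\gamma=\mu\rho/2$.
\end{proof}

For $T>2$, fix $\zeta_T\in C_0^\infty(0,T)$ with values in $[0,1]$, equal to $1$
on $[1,T-1]$, and with derivatives bounded independently of $T$.

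\begin{prop}\label{step}
Let $N$ be large, $\mu=c_1N^{-d-5}$, and $\lambda(p)+1\le\lambda(p')\le N^2$.
There is a potential
\begin{equation}\label{pulse}
V(t,x)=\zeta_T(t)\big(\mu Q_b(x)+2\alpha\cos(\omega t)W(x)\big),
\end{equation}
with $b\in[-1,1]^{2d}$ and
\[
0<\alpha\le\mu,\qquad 0<\omega\le\lambda(p')-\lambda(p)+1,\qquad
N^3\le T\le CN^{8d+13},
\]
for which the solution of \eqref{schr} with $u(0)=e_p$ has the following
properties.

a) For $0\le t\le T$, $u(t)$ is within $CN^{-3}$ of a unit vector in the span of
$e_p$ and $e_{p'}$.

b) $u(T)$ is within $CN^{-3}$ of a unimodular multiple of $e_{p'}$.
\end{prop}

\begin{proof}
Take $b$ and $\gamma$ from Proposition \ref{separate}, and let
$\omega=E(p')-E(p)\ge1/2$. By \eqref{coupling}, each of the $d$ factors of
$\kappa=\langle W\varphi_p,\varphi_{p'}\rangle$ has absolute value at least
$cN^{-3}-C\mu$. Hence $|\kappa|\ge cN^{-3d}$. Apply Proposition \ref{rabi} to
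$A=H+\mu Q_b$, with
\[
\alpha=\gamma|\kappa|N^{-3},\qquad
T=\frac{\pi N^3}{2\gamma\kappa^2}\le CN^{3+(2d+10)+6d}.
\]
The error there is at most $27N^{-3}$. Replacing $\varphi_p$ and $\varphi_{p'}$
by $e_p$ and $e_{p'}$ costs $O(\mu)$. Inserting $\zeta_T$ changes the potential
by $O(\mu)$ during a time at most $2$, and by Duhamel's formula this also costs
$O(\mu)$.
\end{proof}

\section{Growth of the energy}
\label{sec:lower}

We can now complete the proof of Theorem \ref{box}. Suppose that the gap
condition in part (a) fails. Then there are $X_j\to\infty$ and $\delta_j\to0$
such that
\[
X_{j+1}\ge4X_j,\qquad G(X_j)\le X_j^{\delta_j}.
\]
By discarding initial terms we can make $X_1$ as large as we wish.

Fix $p^0\in\N^d$. We build a potential in stages, starting at $t=0$ with the
index $p=p^0$. Stage $j$ continues as long as $\lambda(p)<X_j/2$. In that case
the definition of $G$ provides an index $p'$ with
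\[
\lambda(p)+1\le\lambda(p')\le\lambda(p)+G(X_j)+2\le X_j .
\]
We apply a translate in time of the pulse \eqref{pulse}, with $N=\sqrt{X_j}$,
and replace $p$ by $p'$. Each stage has at least one and at most $X_j$ steps.
Stage $j$ ends with an index $p^j$ at a time $t_j$, where $t_j\to\infty$ and
\begin{equation}\label{times}
X_j/2\le\lambda(p^j)\le X_j,\qquad
t_j\le C\sum_{i\le j}X_i^{1+(8d+13)/2}\le CX_j^{4d+15/2}.
\end{equation}
In particular $t_j^{-\sigma}X_j\to\infty$.

Let $V$ be the sum of all the pulses. During stage $j$, its derivatives of order
$n$ are bounded by $C_nX_j^{-3}(X_j^{\delta_j}+3)^n$, which tends to $0$. Thus
$V\in\cV_0$, and $V$ tends to $0$ in $\cV_0$ as more initial terms are
discarded.

Let $v$ be the solution with $v(0)=e_{p^0}$. Since $V=0$ for $t\le0$, it is
regular by Proposition \ref{regularity} (c). The evolution is unitary, so the
errors in Proposition \ref{step} at worst add up. Their total is at most
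\[
\e_0=C\sum_jX_j\cdot X_j^{-3/2}\le CX_1^{-1/2}<1/4 .
\]
Hence $v(t_j)$ is within $\e_0$ of a unimodular multiple of $e_{p^j}$, and
\[
\|\nabla v(t_j)\|^2\ge\lambda(p^j)\,|\langle v(t_j),e_{p^j}\rangle|^2\ge X_j/4 .
\]
This proves \eqref{growth}, so $\Omega$ is not stable. Together with Proposition
\ref{gapstable}, we have part (a) and the first statement of part (b).

For the second statement of (b), fix $u(0)\ne0$. Let $\mathcal O_n$ be the set
of potentials in $\cV_0$ for which
\[
\lambda(p)\,|\langle u(t),e_p\rangle|^2>nt^\sigma
\quad\mbox{for some $t>n$ and some $p$}.
\]
It is open by Duhamel's formula, and \eqref{growth} holds on
$\bigcap_n\mathcal O_n$. By Baire's theorem it suffices to show that
$\mathcal O_n$ is dense. Potentials of compact support are dense in $\cV_0$. Let
$V_0$ be one of them, vanishing for $t\ge T_0>0$, and choose $p^0$ so that the
corresponding solution has $a=|\langle u(T_0),e_{p^0}\rangle|>0$. Add to $V_0$
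the potential $V(t-T_0,x)$ built from $p^0$. For the new solution,
$|\langle u(T_0+t),v(t)\rangle|=a$ for all $t\ge0$. Therefore
\[
|\langle u(T_0+t_j),e_{p^j}\rangle|\ge a-\e_0\|u\|\ge a/2
\]
if $X_1$ is large. By \eqref{times} the new potential belongs to every
$\mathcal O_n$, and it is as close to $V_0$ as we wish.

For part (c), Proposition \ref{gaps} in Appendix B gives $G(X)=O(\log X)$. So we
can take $X_j=4^{j-1}X_1$. If $t_{j-1}\le t\le t_j$, then by Proposition
\ref{step} (a), $v(t)$ is within $1/4$ of a unit vector spanned by
eigenfunctions with eigenvalues at least $X_{j-1}/2=X_j/8$. Hence
\begin{equation}\label{alltimes}
t^{-\sigma}\|\nabla v(t)\|^2\ge c\,t_j^{-\sigma}X_j\to\infty .
\end{equation}
The same conclusion holds for any function with values in $H^1_0$ that stays
within $1/4$ of $v$ in $L^2$.

It remains to prove (d). We may assume that $d=3$, so that $\sigma=1/20$, since
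a solution can be multiplied by a stationary solution in the other variables. By
Gauss's theorem, every positive integer congruent to $3$ modulo $8$ is a sum of
three odd squares. Thus $G$ is bounded, and we can again take $X_j=4^{j-1}X_1$.
The frequencies $\omega$ of all the pulses are at most $B/2$ for some fixed $B$.

Let $\tilde V=\vartheta_B*V$, the convolution being in $t$. Then
$\tilde V\in\cV_0$. It is a polynomial of degree at most $6$ in $x$, and its
coefficients are bounded functions of $t$ with spectrum in $[-B,B]$. By
Bernstein's inequality, $\tilde V$ is analytic. For $|\omega|\le B/2$,
\[
\vartheta_B*(\zeta_Te^{i\omega t})-\zeta_Te^{i\omega t}
=e^{i\omega t}\int\vartheta_B(s)e^{-i\omega s}\big(\zeta_T(t-s)-\zeta_T(t)\big)\,ds,
\]
and the $L^1$ norm of this function is at most
$\|\zeta_T'\|_{L^1}\int|s\vartheta_B(s)|\,ds\le C$. Each pulse is therefore
changed by $O(\mu)$ in $L^1(\R;L^\infty)$, and
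\[
\|\tilde V-V\|_{L^1(\R;L^\infty)}\le C\sum_jX_j\cdot X_j^{-4}<1/8 .
\]
By Proposition \ref{regularity} (c), there is a regular solution $u$ for the
potential $\tilde V$ with $\|u(0)-e_{p^0}\|<1/8$. By Duhamel's formula it stays
within $1/4$ of $v$, so it satisfies \eqref{alltimes}. Theorem \ref{box} is
proved.

\section{Moving walls}
\label{sec:walls}

Theorem \ref{ball} also applies to a free particle in a ball that is shaken and
made to pulsate. Let the ball have center $c(t)$ and radius $R(t)\ge R_0>0$,
where $c$, $R$ and each of their derivatives are bounded. Let $\psi$ be a smooth
solution of $i\pa_t\psi=-\Delta\psi$ that vanishes on the moving boundary.
Define $y$, $s$ and $u$ by $x=c+Ry$, $ds=R^{-2}dt$ and
\[
\psi(t,x)=R^{-d/2}\exp\Big(\frac i4R\dot R|y|^2+\frac i2R\,\dot c\cdot y\Big)\,u(s,y).
\]
This classical substitution removes the first order terms, and $u$ solves
\eqref{schr} in the unit ball with
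\[
V(s,y)=\frac14R^3\ddot R\,|y|^2+\frac12R^3\,\ddot c\cdot y-\frac14R^2|\dot c|^2 .
\]
Here dots denote derivatives in $t$. The potential is admissible, $ds/dt$ is
bounded above and below, and the Sobolev norms of $\psi$ and $u$ are comparable.
Theorem \ref{ball} thus excludes Fermi acceleration at any polynomial rate,
although angular momentum is not conserved.

\begin{prop}
For all $k$ and all $\e>0$, $\|\psi(t)\|_{H^k}=O(|t|^\e)$ as $|t|\to\infty$.
\end{prop}

\section*{Appendix A: Regularity of solutions}

We use the following standard fact (see \cite{P}, Chapter 5). If $V$ is
admissible, $g\in C^1(\R;L^2)$ and $w(t_0)\in\cD$, then the solution of
$i\pa_tw=(H+V)w+g$ given by Duhamel's formula lies in
$C^1(\R;L^2)\cap C(\R;\cD)$.

\begin{prop}\label{regularity}
Let $V$ be admissible, and let $u$ be a solution of order $k$. The following
hold with constants independent of $u$, $t$ and $t'$.

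a) $\cN_k(t)\le C\cN_k(t')$ for $|t-t'|\le1$.

b) $\|\pa_t^{k-1}u(t)\|_{H^2}\le C\cN_k(t)$. In the ball,
$\cN_k(t)\asymp\|u(t)\|_{H^{2k}}$.

c) If $u\in C^\infty(I;\cD)$ for some open interval $I$, then $u$ is regular.
The initial values of regular solutions are dense in $L^2$.
\end{prop}

\begin{proof}
For $j\le k$, the function $u_j=\pa_t^ju\in C(\R;L^2)$ satisfies
\begin{equation}\label{differentiated}
i\pa_tu_j=(H+V)u_j+\sum_{n<j}\binom jn(\pa_t^{j-n}V)u_n
\end{equation}
in the weak sense, and so it is given by Duhamel's formula. Gronwall's
inequality yields (a).

The first inequality of (b) follows from \eqref{differentiated} with $j=k-1$,
since $\|w\|_{H^2}\le C\|Hw\|$ on $\cD$. In the ball, elliptic regularity and
induction on $l$ give $\|u_j\|_{H^{2l}}\le C\cN_{j+l}$ for $j+l\le k$.
Conversely, induction on $j$ gives $\|u_j\|_{H^{2k-2j}}\le C\|u\|_{H^{2k}}$.

In (c), take $j=k$ in \eqref{differentiated}. The sum on the right belongs to
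$C^1(\R;L^2)$, and $u_k(t_0)\in\cD$ for $t_0\in I$. Hence $u$ has order $k+1$,
and by induction it is regular. For the density, let $w$ be a finite sum of
eigenfunctions and let $\e>0$. Multiply $V$ by a smooth function of $t$ with
values in $[0,1]$ that vanishes for $t\le-\e$ and equals $1$ for $t\ge0$. The
solution for this potential that equals $w$ at $t=-\e$ is regular, by what we
have just proved. For $t\ge0$ it agrees with a solution for $V$, which is
therefore regular too. Its value at $t=0$ tends to $w$ as $\e\to0$.
\end{proof}

\section*{Appendix B: Spectral gaps of boxes}

The following bound belongs to the classical theory of lattice points in
ellipsoids. The method is that of Jarn\'\i k \cite{J2}, and we include a proof
for completeness.

\begin{prop}\label{gaps}
For every box of dimension $d\ge4$, $G(X)=O(\log X)$.
\end{prop}

\begin{proof}
By fixing $p_i=1$ for $i>4$ we reduce to $d=4$. Write
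$\lambda(x)=\sum r_ix_i^2$ and $\mathrm e(y)=e^{2\pi iy}$. Choose
$w\in C_0^\infty(0,\infty)$ with $w\ge0$ and $w((4r_i)^{-1/2})>0$ for each $i$.
For large real $N$, put
\[
S(\theta)=\sum_nw(n/N)\,\mathrm e(\theta n^2),\qquad
I(\theta)=\int w(x/N)\,\mathrm e(\theta x^2)\,dx .
\]
Suppose that $\theta=l/q+\beta$, with $(l,q)=1$, $1\le q\le N$ and
$|\beta|\le1/(qN)$. By Dirichlet's theorem every $\theta$ has this form. Poisson
summation gives
\[
S(\theta)=\frac1q\sum_{j\in\Z}\ \sum_{n\bmod q}\mathrm e\Big(\frac{ln^2+jn}q\Big)
\int w(x/N)\,\mathrm e(\beta x^2-jx/q)\,dx .
\]
The Gauss sums are at most $\sqrt{2q}$ in absolute value. The integrals are
$O(N(1+N^2|\beta|)^{-1/2})$ by van der Corput's lemma. For $|j|\ge C$ they are
$O(N(q/Nj)^2)$, by two integrations by parts. Hence
\begin{equation}\label{weyl}
|S(\theta)|\le CNq^{-1/2}(1+N^2|\beta|)^{-1/2}.
\end{equation}
Fix a small $\delta>0$. If $|t|\le\delta/N$, we can take $l=0$ and $q=1$ for
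$\theta=r_it$, and no phase with $j\ne0$ is stationary. Thus
$S(r_it)=I(r_it)+O(N^{-10})$ in that range.

Let $\psi(s)=(1-s^2)\vartheta(Ks)^2$, with $K$ so large that $\int\psi>0$. Then
$\psi\le0$ outside $(-1,1)$, and $\psi(s)=\int\tilde\psi(t)\,\mathrm e(st)\,dt$
with $\tilde\psi\in C_0^\infty(\R)$. For $g=C_0\log N$, consider
\[
\mathcal S=\sum_{p\in\N^4}\psi\Big(\frac{\lambda(p)-N^2}g\Big)\prod_iw(p_i/N)
=g\int\tilde\psi(gt)\,\mathrm e(-N^2t)\prod_iS(r_it)\,dt .
\]
If $S$ is replaced by $I$, the sum becomes an integral. By the coarea formula
that integral equals $(c+o(1))gN^2$, with $c>0$ independent of $C_0$.

The replacement causes a negligible error for $|t|\le\delta/N$. Since
$|I(\theta)|\le C|\theta|^{-1/2}$, the integral of $|I(r_it)|^4$ over
$|t|\ge\delta/N$ is $O(N)$. It remains to integrate $|S(r_it)|^4$ over
$\delta/N\le|t|\le C/g$. By \eqref{weyl}, the arc with $l=0$ contributes $O(N)$,
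and every other arc contributes $O(N^2/q^2)$. For those other arcs,
$1\le|l|\le Cq/g+1/N$, which leaves $O(q/g)$ values of $l$ for each $q$. The
total is $O(N+g^{-1}N^2\log N)$. By H\"older's inequality,
\[
\mathcal S=gN^2\big(c+o(1)+O(1/C_0)\big).
\]
This is positive if $C_0$, and then $N$, is large. So there is an eigenvalue
within $C_0\log N$ of $N^2$ for every large $N$.
\end{proof}

\end{document}
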